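\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\gin}{g_{\mathrm{in}}}
\newcommand{\pf}[1]{\medskip\noindent{\sl Proof of #1.}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hydrodynamic limit and clustering at fixed inelasticity for the Boltzmann equation for granular media}
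\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study freely cooling {\it inelastic hard spheres} on the torus in dimension $N\ge2$, when the Knudsen number $\eps$ tends to zero and the restitution coefficient $\alpha$ stays {\it fixed}. For $\alpha\in[\alpha_*,1)$, with $\alpha_*$ independent of the data, and for smooth data of any size without vacuum, we prove that the solution exists on any compact time interval before the first caustic and converges at rate $\eps$ to the pressureless Euler flow. We obtain a local Haff law and we identify the local velocity distribution, which in general is not the homogeneous cooling profile. For every $\alpha\in(0,1)$ we prove the clustering instability in a fully nonlinear form: in a large enough box, arbitrarily small perturbations of the homogeneous cooling state come close to any prescribed density pattern.
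\end{abstract}

\textbf{Mathematics Subject Classification}: 76P05, 76T25, 35Q20, 82C40.

\textbf{Keywords}: inelastic Boltzmann equation; granular gases; hydrodynamic limit; pressureless Euler system; homogeneous cooling state; clustering; Haff's law.

\tableofcontents

\section{Introduction}

\subsection{The model and main result}

A dilute gas of grains is described by a density $f(t,x,v)\ge0$, where $x\in\T^N=\R^N/\mathbb Z^N$, $v\in\R^N$ and $N\ge2$. Without forcing it obeys
\begin{equation}\label{B}
\partial_tf+v\cdot\nabla_xf=\frac1\eps\,Q(f,f).
\end{equation}
Here $\eps>0$ is the Knudsen number. Equivalently, the mean free path is of order one and the box has side $1/\eps$. We use the symmetric form of the collision operator,
\[
\int Q(g,h)\,\psi\,dv=\frac12\iiint b(\hat z\cdot\sigma)\,|z|\,g_*\,h\,(\psi'+\psi'_*-\psi-\psi_*)\,d\sigma\,dv\,dv_*,
\]
where $\sigma\in\Sp^{N-1}$, $z=v-v_*$, $\hat z=z/|z|$, and stars and primes denote evaluation at $v_*$ and at
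\[
v'=v+\frac{1+\alpha}4\,(|z|\sigma-z),\qquad v'_*=v_*-\frac{1+\alpha}4\,(|z|\sigma-z).
\]
The restitution coefficient $\alpha\in(0,1)$ is constant. As in \cite{MM3,MM4}, the function $b$ is Lipschitz, non-decreasing, convex and bounded between two positive constants. We normalize it by $\int b\,d\sigma=1$. Hard spheres in dimension three correspond to a constant $b$. Collisions conserve mass and momentum, while for some $c_b>0$
\begin{equation}\label{diss}
\int Q(f,f)\,|v|^2\,dv=-c_b\,(1-\alpha^2)\iint f f_*\,|z|^3\,dv\,dv_* .
\end{equation}
Equation (\ref{B}) is Galilean invariant. It is also invariant under
\begin{equation}\label{scal}
f\longmapsto \mu^Nf(t/\mu,x,\mu v),\qquad \mu>0 .
\end{equation}

We call {\it cooling profile} a positive Schwartz function $G$ such that
\[
\nabla_w\cdot(wG)=Q(G,G),\qquad \int G\,dw=1,\qquad\int G\,w\,dw=0 .
\]
Then $(t/\eps)^NG(tv/\eps)$ solves (\ref{B}); this is the {\it homogeneous cooling state}. The {\it mass scaling} $h\mapsto\rho^{N+1}h(\rho\,\cdot)$ turns $G$ into a solution $G_\rho$ of the same equation with mass $\rho$. We shall use the following results of Mischler and Mouhot, written in our normalization.

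\begin{theo}[{\cite[Theorem 1.1]{MM2}, \cite[Theorem 1.1]{MM3}}]\label{th:MM}
A cooling profile exists for every $\alpha\in(0,1)$. There is $\alpha_1<1$ such that it is unique for $\alpha\in[\alpha_1,1)$, and the following holds.
\begin{itemize}
\item[(i)] For $\alpha\in[\alpha_1,1)$, the operator
\[
\LL h=2Q(G,h)-\nabla_w\cdot(wh),
\]
acting on the functions of $L^1(e^{|w|^{1/2}}dw)$ with zero mass and momentum, has no spectrum in $\{\mathrm{Re}\,\mu\ge0\}$.
\item[(ii)] For each $M$ there is $\alpha_2(M)\in[\alpha_1,1)$, and for $\alpha\in[\alpha_2(M),1)$ there are $C,\lambda>0$, with the following property. If $F\ge0$ solves $\partial_tF=Q(F,F)$, and $F(0)$ has unit mass, zero momentum, unit energy and third moment at most $M$, then
\[
\int\big|t^{-N}F(t,w/t)-G(w)\big|\,(1+|w|^2)\,dw\le C\,t^{-\lambda},\qquad t\ge1 .
\]
\end{itemize}
\end{theo}

By (\ref{diss}), the formal limit of $f$ as $\eps\to0$ is $\rho\,\delta_{v=u}$, where
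\begin{equation}\label{E}
\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u=0 .
\end{equation}
For smooth data $\rho_0>0$ and $u_0$, this pressureless Euler system is solved by
\[
u(t,y+tu_0(y))=u_0(y),\qquad \rho(t,y+tu_0(y))=\frac{\rho_0(y)}{\det(I+t\nabla u_0(y))},
\]
up to the first {\it caustic time} $T_*\in(0,\infty]$ at which the determinant vanishes somewhere.

Here is a short form of our main result. Strong solutions and the weighted Sobolev spaces $X^k_q$ are defined in Subsection~\ref{ss:not}.

\begin{theo}\label{th:main}
\begin{itemize}
\item[(a)] There is $\alpha_*\in(0,1)$, depending only on $N$ and $b$, such that the following holds for $\alpha\in[\alpha_*,1)$. Let $\fin\ge0$ be smooth and rapidly decaying with all its derivatives, with density $\rho_0>0$ and mean velocity $u_0$, and let $T<T_*$. For $\eps$ small enough, (\ref{B}) has a unique strong solution on $[0,T]$ with datum $\fin$. Its density and mean velocity differ from the solution of (\ref{E}) by $O(\eps)$, uniformly on $[0,T]\times\T^N$.
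\item[(b)] Let $\alpha\in(0,1)$ be arbitrary and let $G$ be any cooling profile. Let $\rho_*$ be a smooth positive probability density on $\T^N$, and let $\delta>0$, $k\ge2N$, $q\ge3$. For each fixed $\eps$ small enough there are strong solutions $f^n$ of (\ref{B}) on intervals $[0,T_n]$, with unit total mass and zero total momentum, such that
\[
f^n(0)\underset{n\to\infty}{\longrightarrow}G\ \hbox{ in }X^k_q,\qquad \Big\|\int f^n(T_n)\,dv-\rho_*\Big\|_{L^\infty}\le\delta .
\]
\end{itemize}
\end{theo}

In (b) the target $\rho_*$ may put almost all the mass in an arbitrarily small volume. The size of the box depends on the target, but not on the size of the initial perturbation.

\subsection{Rescaled variables and the limit $\eps\to0$}

Let $u$ solve the second equation in (\ref{E}), and put $A=\nabla u=(\partial_ju_i)_{i,j}$. For $t_0\ge0$ we set
\begin{equation}\label{change}
\theta=t+t_0=e^s,\qquad f(t,x,v)=\Big(\frac\theta\eps\Big)^Ng\Big(s,x,\frac{\theta\,(v-u(t,x))}\eps\Big).
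\end{equation}
We regard $g$ as a function of $s$ or of $t$, as convenient. The homogeneity of $Q$ and the equation for $u$ show that (\ref{B}) is equivalent to
\begin{equation}\label{R}
\partial_sg+Dg=Q(g,g),\qquad Dg=\nabla_w\cdot(wg)+\eps\,w\cdot\nabla_xg+\theta\,V(t)g,
\end{equation}
where
\[
V(t)g=u\cdot\nabla_xg-(Aw)\cdot\nabla_wg .
\]
Let $\rho^\eps$ and $u^\eps$ be the density and mean velocity of $f$. Then $\rho^\eps=\int g\,dw$ and, with $j=\int g\,w\,dw$,
\begin{equation}\label{cont}
\partial_t\rho^\eps+\nabla\cdot(\rho^\eps u)=-\frac\eps\theta\,\nabla\cdot j,\qquad \rho^\eps(u^\eps-u)=\frac\eps\theta\,j .
\end{equation}

When $\eps=t_0=0$, the trajectories $x=y+tu_0(y)$ decouple in (\ref{R}). On one of them, with $B=\nabla u_0(y)$, $\rho_0=\rho_0(y)$ and $A=B(I+tB)^{-1}$, we are led to the problem
\begin{equation}\label{H}
\left\{\begin{array}{l}
t\,\partial_t\Gamma+\nabla_w\cdot(w\Gamma)-t\,(Aw)\cdot\nabla_w\Gamma=Q(\Gamma,\Gamma),\qquad 0<t\le T,\\[2mm]
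\Gamma\ge0,\qquad\int\Gamma\,w\,dw=0,\qquad \Gamma(t)=G_{\rho_0}+O(t)\ \hbox{ in }\Ss(\R^N).
\end{array}\right.
\end{equation}
This is the equation of homoenergetic flows \cite{Ce}, in self-similar variables and started from infinite temperature. The velocity gradient enters it at leading order.

\subsection{Physical and mathematical motivation}

Mischler and Mouhot proved uniqueness and stability, for small inelasticity, of the steady state of the diffusively excited gas \cite{MM4} and of the cooling profile of the unforced gas \cite{MM3}. These states replace the Maxwellian in granular kinetic theory. Two central questions then concern space-dependent solutions: which fluid equations they lead to, and whether a homogeneous gas stays homogeneous. We refer to the surveys \cite{Vi,CHMR,Go}.

Space-dependent solutions have been constructed near vacuum by Alonso \cite{Al}, and near the steady state of \cite{MM4} by Tristani \cite{Tr}. Two works on hydrodynamic limits are closest to ours. Jabin and Rey \cite{JR} derived the pressureless Euler system at fixed inelasticity in dimension one, also past shocks, using a one-dimensional interaction functional. Alonso, Lods and Tristani \cite{ALT} derived a forced incompressible Navier--Stokes--Fourier system in higher dimension, when $1-\alpha=O(\eps^2)$ and the data are $O(\eps)$-close to the cooling profile. They state the extension of \cite{JR} to higher dimension as an open question \cite[Section 1.1]{ALT}. Theorem~\ref{th:main}(a) answers it for $\alpha\in[\alpha_*,1)$, as long as the limit flow is smooth.

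The clustering instability was predicted from granular hydrodynamics and observed in simulations by Goldhirsch and Zanetti \cite{GZ}. Efrati, Livne and Meerson \cite{ELM} argued, on the basis of hydrodynamic computations, that its nonlinear stage is a flow by inertia. We know of no earlier proof of clustering for the Boltzmann equation. Theorems~\ref{th:main}(b) and \ref{th:anc} establish both the instability and this description of its nonlinear stage.

\subsection{Notation}\label{ss:not}

Let $\la w\ra=\sqrt{1+|w|^2}$. For integers $k,q\ge0$ we use the spaces
\[
E^k_q=W^{k,1}(\R^N;\la w\ra^qdw),\qquad X^k_q=W^{k,1}(\T^N\times\R^N;\la w\ra^qdx\,dw),
\]
with norms $|\cdot|_{k,q}$ and $\|\cdot\|_{k,q}$. We put $|\cdot|_q=|\cdot|_{0,q}$ and $\Ss=\bigcap_{k,q}X^k_q$. For a multi-index $a=(a_x,a_w)$ we write $\partial^a=\partial_x^{a_x}\partial_w^{a_w}$ and $[a]=2|a_x|+|a_w|$. We shall use the embeddings
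\[
\sup_x|h(x,\cdot)|_q\le C\|h\|_{N,q},\qquad \|h\|_{L^\infty}\le C\|h\|_{2N,0}.
\]
By {\it interpolation} we mean that for $\eta\in(0,1)$ there are $k_\eta,q_\eta$ with $\|h\|_{k,q}\le C\|h\|_{0,0}^{1-\eta}\|h\|_{k_\eta,q_\eta}^\eta$, and likewise in $E^k_q$.

For a compact interval $I$, let $Y^k_q(I)=C(I;X^k_q)\cap L^1(I;X^k_{q+1})$. A {\it strong solution} is a non-negative distributional solution which lies in $Y^{2N}_3(I)$ for all compact subintervals $I$ of its interval of definition. The change of variables (\ref{change}) preserves this class.

Finally, $\nu_g=|\cdot|*g$, the gain term $Q^+$ is defined by $2Q(g,h)=2Q^+(g,h)-\nu_gh-\nu_hg$, and
\[
\kappa(g)=\int g\,dw-\gamma\int|g|\,dw,
\]
where $\gamma\in(0,1)$ is the Povzner constant of Lemma~\ref{lem:Q}.

\subsection{Summary of the results}

The first theorem contains Theorem~\ref{th:main}(a).

\begin{theo}\label{th:hydro}
There is $\alpha_*=\alpha_*(N,b)\in[\alpha_1,1)$ with the following property. Let $\alpha\in[\alpha_*,1)$, let $0\le\fin\in\Ss$ have density $\rho_0>0$ and mean velocity $u_0$, and let $T<T_*$, $k\ge2N$, $q\ge3$. There are $\eps_0,C,\lambda>0$ such that for $0<\eps\le\eps_0$:
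\begin{itemize}
\item[(i)] Equation (\ref{B}) has a unique strong solution $f^\eps$ on $[0,T]$ with datum $\fin$. The function $g^\eps$ defined by (\ref{change}) with $t_0=\eps$ satisfies $\|g^\eps(t)\|_{k,q}\le C$.
\item[(ii)] The density, mean velocity and temperature $\Theta^\eps=(N\rho^\eps)^{-1}\int f^\eps|v-u^\eps|^2dv$ satisfy, on $[0,T]\times\T^N$,
\[
|\rho^\eps-\rho|+|u^\eps-u|\le C\eps,\qquad C^{-1}\le(1+t/\eps)^2\,\Theta^\eps\le C .
\]
\item[(iii)] The gas is in a local cooling state for $\eps\ll t\ll1$:
\[
\|g^\eps(t)-G_{\rho_0}\|_{k,q}\le C\big(t+\eps+(1+t/\eps)^{-\lambda}\big).
\]
\item[(iv)] For each $t\in(0,T]$, as $\eps\to0$,
\[
\Big(\frac\eps\theta\Big)^Nf^\eps\Big(t,x,u^\eps+\frac{\eps w}\theta\Big)\longrightarrow\rho^{N+1}\,\Gamma_{t\nabla u}(\rho w)\quad\hbox{in }X^k_q .
\]
Here $\Gamma_Z$ is a probability density which depends only on the matrix $Z$ and on $\alpha,b,N$, and $\Gamma_0=G$. Along each trajectory the limit is the unique solution of (\ref{H}). It can be isotropic throughout a time interval only if the symmetric part of $\nabla u$ is a multiple of the identity there.
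\end{itemize}
\end{theo}

The second theorem constructs solutions which emanate from the homogeneous cooling state. It implies Theorem~\ref{th:main}(b).

\begin{theo}\label{th:anc}
Let $\alpha\in(0,1)$ and let $G$ be any cooling profile. Let $\rho_0=1$, let $u_0$ be a trigonometric polynomial, and let $T<T_*$, $\zeta\in(0,1)$, $k\ge2N$, $q\ge3$. There are $\eps_0,C>0$ such that for $0<\eps\le\eps_0$ equation (\ref{B}) has a strong solution $f^\eps$ on $(0,T]$ which satisfies, with $t_0=0$ in (\ref{change}),
\[
\|g^\eps(t)-G\|_{k,q}\le C\,t^\zeta,\qquad|\rho^\eps-\rho|\le C\eps,\qquad|u^\eps-u|\le C\eps\,t^{\zeta-1}.
\]
\end{theo}

\begin{rem}\rm
1) For $\alpha\ge\alpha_1$ the profile $G$ is isotropic, by uniqueness. Point (iv) therefore shows that local equilibrium fails at leading order at macroscopic times, in agreement with the lack of scale separation discussed in \cite{Go}. A closure still holds, but it involves $t\nabla u$.

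2) The restriction $\alpha\ge\alpha_*$ comes only from the space-homogeneous stability theory. For every $\alpha\in(0,1)$, strong solutions converge to the pressureless flow provided they exist (Proposition~\ref{prop:cond}). For $\alpha<\alpha_*$ we prove existence only for the solutions of Theorem~\ref{th:anc}.

3) We do not treat times beyond $T_*$, data with vacuum, or the gas with diffusive forcing.
\end{rem}

\subsection{Method of proof and plan of the paper}

No entropy is available, and the reference state is unstable. The first observation is that the gas cools so fast that the interval $0\le t\le T$ has length only $O(|\log\eps|)$ in the variable $s$. A crude estimate, which lets errors grow like $e^{\Lambda s}=\theta^\Lambda$, then loses a fixed power of $\theta$. It is enough to build approximate solutions with error $O(\theta^{K})$, $K>\Lambda$, uniformly in $\eps$. High-order approximations are used in this way by Caflisch \cite{Ca} for the elastic Euler limit and by Grenier \cite{Gr} for nonlinear instability.

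The second observation is that the momentum mode grows exactly like $e^s$. Over the time available it amplifies the streaming term, of size $\eps$, by a factor $\theta/\eps$. The result has the size $\theta$ of the other perturbation in (\ref{R}). Hence an expansion in powers of $\eps$ is in fact an expansion in powers of $\theta$. The only possible resonance is removed by a cancellation of momentum.

The third observation is that no stability is needed to construct solutions coming from $s=-\infty$. At each order we only need a circle free of spectrum, and quasi-compactness provides one for every $\alpha$.

Section~\ref{s:est} contains the estimates on (\ref{R}), and Section~\ref{s:spec} the spectral study. Theorems~\ref{th:anc} and \ref{th:main}(b) are proved in Section~\ref{s:clus}, and Theorem~\ref{th:hydro} in Section~\ref{s:hydro}. The estimates on $Q$ are gathered in the appendix.

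\section{Estimates on the rescaled equation}\label{s:est}

In this section $\alpha\in(0,1)$ is arbitrary and $u$ is fixed and smooth on $[0,T]$. We treat $\eps,t_0\in[0,1]$ as independent parameters in (\ref{R}). The interval $I=[s_0,s_1]$ or $(-\infty,s_1]$ is such that $t=e^s-t_0\in[0,T]$ on $I$. Constants may depend on $u$ and $T$. They do not depend on $\eps$, $t_0$ or $I$ unless this is stated.

\subsection{The linear problem}

Given $k$ and $q$, a real function $\bar g\in C(I;X^k_{q+1})$ is called {\it $(c,M)$-admissible} if, for all $(s,x)$ and $|a|\le k$,
\[
\kappa(\bar g(s,x,\cdot))\ge c>0,\qquad|\partial^a\bar g(s,x,\cdot)|_{q+1}\le M .
\]
It need not be non-negative. The second condition follows from a bound in $X^{k+N}_{q+1}$.

\begin{prop}\label{prop:lin}
Let $k\ge0$, $q\ge3$ and $c,M>0$. There are $\Lambda\ge1$ and $C$ such that, if $\bar g$ is $(c,M)$-admissible, the problem
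\[
\partial_sh+Dh=2Q(\bar g,h)+S,\qquad h(s_0)\in X^k_q,\quad S\in L^1(I;X^k_q),
\]
has a unique solution in $Y^k_q(I)$, and
\begin{align*}
\NN(h)&:=\sup_Ie^{\Lambda(s_1-s)}\|h\|_{k,q}+\int_Ie^{\Lambda(s_1-s)}\|h\|_{k,q+1}\,ds\\
&\le C\,e^{\Lambda(s_1-s_0)}\|h(s_0)\|_{k,q}+C\int_Ie^{\Lambda(s_1-s)}\|S\|_{k,q}\,ds .
\end{align*}
If $s_0=-\infty$ and the last integral is finite, there is a solution, linear in $S$, which satisfies this bound without the initial term.
\end{prop}

\pf{Proposition \ref{prop:lin}}

\step{1. A priori estimate} For $|a|\le k$ we have
\[
(\partial_s+D)\partial^ah=2Q(\bar g,\partial^ah)+J_a+\partial^aS,
\]
where $J_a$ collects the commutator with $D$ and the remaining Leibniz terms. Only two kinds of terms in $J_a$ lose a power of $\la w\ra$:
\[
Q(\partial^{a-a'}\bar g,\partial^{a'}h)\ \hbox{ with }a'<a,\qquad\big((\partial_x^\beta A)w\big)\cdot\nabla_w\partial^{a-(\beta,0)}h\ \hbox{ with }\beta\ne0 .
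\]
Both involve a derivative $\partial^{a'}h$ with $|a'|\le k$ and $[a']<[a]$. All other terms are derivatives of order at most $k$ with bounded coefficients.

Thus $\partial^ah$ solves a transport equation with smooth coefficients and right-hand side in $L^1(I;X^0_q)$, and we may compute along characteristics. The vector field has bounded divergence and its $w$-component is $O(|w|)$. By (\ref{Q1}) and (\ref{Q3}),
\[
\frac d{ds}\|\partial^ah\|_{0,q}+c\,\|\partial^ah\|_{0,q+1}\le C\|h\|_{k,q}+C\!\!\sum_{|a'|\le k,\ [a']<[a]}\!\!\|\partial^{a'}h\|_{0,q+1}+\|\partial^aS\|_{0,q}.
\]
Multiply by $\eta^{[a]}$ and sum over $a$. For $\eta$ small, the sums on the right are absorbed by half of the damping term. Gronwall's lemma gives the estimate.

\step{2. Existence} Replace $2Q(\bar g,h)$ by $2\mu Q(\bar g,h)-(1-\mu)c\la w\ra h$, with $\mu\in[0,1]$. Step 1 holds uniformly in $\mu$. For $\mu=0$ the problem is solved by characteristics for smooth compactly supported data, and by density in general. The map $h\mapsto2Q(\bar g,h)+c\la w\ra h$ is bounded from $Y^k_q(I)$ to $L^1(I;X^k_q)$. The method of continuity therefore reaches $\mu=1$. If $s_0=-\infty$, solve with source $S\,{\bf 1}_{s\ge-n}$ and let $n\to\infty$. \qed

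\begin{rem}\label{rem:hom}\rm
The same proof applies in $E^k_q$ to complex functions of $w$ alone, with $Dh=\nabla_w\cdot(wh)+i(\xi\cdot w)h$, uniformly for $\xi\in\R^N$, $|\xi|\le1$. Indeed the last term does not affect $|h|$, and its commutators have bounded coefficients.
\end{rem}

Strong solutions are unique. If $g$ and $\tilde g$ are two of them, (\ref{Q3}) gives
\begin{equation}\label{uniq}
\frac d{ds}\|g-\tilde g\|_{0,3}\le C\,(1+\|g+\tilde g\|_{N,4})\,\|g-\tilde g\|_{0,3},
\end{equation}
and the coefficient is integrable in time.

\subsection{From approximate to exact solutions}

\begin{prop}\label{prop:nl}
Let $k\ge2N$, $q\ge3$, and let $c,M,\Lambda$ be as above. There are $\eta_0,C>0$ with the following property. Let $\bar g$ be $(c,M)$-admissible, and assume that its residual $\Rr=\partial_s\bar g+D\bar g-Q(\bar g,\bar g)$ satisfies
\[
\eta:=\int_Ie^{\Lambda(s_1-s)}\|\Rr\|_{k,q}\,ds\le\eta_0 .
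\]
Then (\ref{R}) has a real solution $g$ on $I$ with $\NN(g-\bar g)\le C\eta$ and $\kappa(g)\ge c/2$. Its negative part satisfies
\begin{equation}\label{neg}
\frac d{ds}\|g_-\|_{0,3}\le-\frac c2\,\|g_-\|_{0,4}+C\,(1+\|g\|_{N,4})\,\|g_-\|_{0,3}.
\end{equation}
If $s_0>-\infty$, then $g(s_0)=\bar g(s_0)$, and $g\ge0$ whenever $\bar g(s_0)\ge0$.
\end{prop}

\pf{Proposition \ref{prop:nl}}
The difference $h=g-\bar g$ must solve the linear problem with $S=Q(h,h)-\Rr$ and zero datum. Since $e^{\Lambda(s_1-s)}\ge1$, (\ref{Q2}) gives
\[
\int_Ie^{\Lambda(s_1-s)}\|Q(h,\tilde h)\|_{k,q}\,ds\le C\,\NN(h)\,\NN(\tilde h).
\]
The contraction principle yields $h$ with $\NN(h)\le C\eta$. For $\eta_0$ small this implies $\kappa(g)\ge c/2$. Next, $Q^+(g,g)\ge-2Q^+(g_+,g_-)$, so that
\[
(\partial_s+D)g_-=-{\bf 1}_{g<0}\,Q(g,g)\le2Q^+(|g|,g_-)-\nu_g\,g_- .
\]
Now (\ref{neg}) follows from (\ref{Q3}), and the last assertion from Gronwall's lemma. \qed

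\subsection{Continuation over a bounded number of collision times}

\begin{prop}\label{prop:cont}
Let $k\ge2N$, $q\ge3$, and put $k'=k+N+1$, $q'=q+2k+4$. For any $c,M,\ell>0$ there are $\eps_0,C>0$ such that the following holds. If $0\le\eps\le\eps_0$, $s_1-s_0\le\ell$ and
\[
\gin\ge0,\qquad\int\gin\,dw\ge c,\qquad\|\gin\|_{k',q'}\le M,
\]
then (\ref{R}) has a strong solution $g\in Y^k_q(I)$ with $g(s_0)=\gin$ and $\|g(s)\|_{k,q}\le C$.
\end{prop}

\pf{Proposition \ref{prop:cont}}
Let $Q_n$ be the operator $Q$ with the factor $|z|$ in the kernel replaced by $\min(|z|,n)$. We first solve (\ref{R}) with $Q_n$ in place of $Q$ and without the term $\eps w\cdot\nabla_x$. In the coordinates $x=y+tu_0(y)$, which are smooth on $[0,T]$, this equation reads
\[
\partial_s\bar g+\nabla_w\cdot(w\bar g)-\theta\,(Aw)\cdot\nabla_w\bar g=Q_n(\bar g,\bar g),
\]
and $y$ is a parameter. We use the norm $\sum_{|a|\le k+1}\sup_y|\partial^a\bar g|_{q'-[a]}$, on functions whose derivatives are continuous in $y$. For this norm $Q_n$ is a bounded bilinear map. The linear flow is also bounded, by the description of the commutators in the proof of Proposition~\ref{prop:lin}. Picard iteration gives a local solution. It is non-negative, by the argument leading to (\ref{neg}) and the boundedness of $Q_n$.

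We bound the norm independently of $n$. The mass $m=\int\bar g\,dw$ solves $\partial_tm=-m\operatorname{tr}A$, so it is bounded above and below. The energy is bounded by Gronwall's lemma, since collisions dissipate it. Then $|\bar g|_{q'}$ is bounded, by Lemma~\ref{lem:Q}(iv).

For $a\ne0$ we argue by induction on $[a]$, treating together the indices with the same value of $[a]$. By Lemma~\ref{lem:Q}(iv), the term $2Q_n(\bar g,\partial^a\bar g)$ contributes at most $C|\partial^a\bar g|_{q'-[a]}$. The other Leibniz terms, and the commutators which lose a weight, involve only indices with $[a']<[a]$. These are already bounded with one more weight. The remaining commutators have bounded coefficients and involve indices with $[a']\le[a]$. Gronwall's lemma closes the induction.

Hence $\bar g$ exists on $I$, and its derivatives of order at most $k+1$ are bounded in $E^0_{q+2}$, uniformly in $s,x,n$. It is admissible with constants independent of $n$. Since $0\le|z|-\min(|z|,n)\le|z|^2/n$, its residual in (\ref{R}) is $O(\eps+1/n)$ in $X^k_q$. We take $n$ large and $\eps_0$ small, and apply Proposition~\ref{prop:nl}. \qed

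\section{Spectral study of the linearized problem}\label{s:spec}

Let $\alpha\in(0,1)$ and let $G$ be a cooling profile. By Remark~\ref{rem:hom}, the operators $\LL_\xi=\LL-i\xi\cdot w$, $|\xi|\le1$, generate strongly continuous semigroups on $E^k_q$ for $k\ge0$, $q\ge3$, and
\[
\sup_{0\le s\le1}|e^{s\LL_\xi}h|_{k,q}+\int_0^1|e^{s\LL_\xi}h|_{k,q+1}\,ds\le C\,|h|_{k,q}.
\]
Thanks to this gain of weight, Duhamel's formula gives
\begin{equation}\label{pert}
\|e^{\LL_\xi}-e^{\LL}\|_{E^k_q\to E^k_q}\le C\,|\xi| .
\end{equation}

\begin{prop}\label{prop:qc}
For $k\ge0$ and $q\ge3$, the semigroup $e^{s\LL}$ on $E^k_q$ has negative essential growth bound. In particular $e^\LL$ has only finitely many spectral values of modulus at least one.
\end{prop}

\pf{Proposition \ref{prop:qc}}
We use a splitting in the spirit of \cite{GMM,Tr}. Write $\nu=\nu_G$ and $\KK_Gh=2Q^+(G,h)-\nu_hG$. The function $\nu$ is positive and continuous, and $\nu(w)\ge|w|$ by Jensen's inequality. Let $\eta=(1-\gamma)/4$ and $\varpi=H+\la w\ra^q$. We choose the constant $H$ so large that
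\[
w\cdot\nabla\varpi\le q\la w\ra^q\le\eta\,\nu\,\varpi\quad\hbox{on }\R^N .
\]
By (\ref{Qgain}), $\int|\KK_Gh|\,\varpi\le\gamma|h|_{q+1}+C_H|h|_q$. Hence there is $R$ such that
\[
\int|\KK_Gh|\,\varpi\le(\gamma+\eta)\int|h|\,\nu\,\varpi\qquad\hbox{if $h=0$ on $\{|w|\le R\}$.}
\]
Take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $\{|w|\le R\}$. Set $\mathcal Ah=\KK_G(\chi h)$ and $\mathcal B=\LL-\mathcal A$. By Lemma~\ref{lem:comp} and the Leibniz rule, $\mathcal A$ is compact on $E^k_q$. Solutions of $\partial_sh=\mathcal Bh$ satisfy
\[
\frac d{ds}\int|h|\,\varpi\le(-1+\gamma+2\eta)\int|h|\,\nu\,\varpi=-2\eta\int|h|\,\nu\,\varpi .
\]
Moreover, for a velocity derivative of order $|a|\ge1$,
\[
|\partial^a\mathcal Bh-(\mathcal B-|a|)\partial^ah|_q\le C|h|_{|a|-1,q+1}.
\]
Summing the estimates for $\partial^ah$ with coefficients $\delta^{|a|}$, $\delta$ small, shows that $e^{s\mathcal B}$ decays exponentially on $E^k_q$. A compact perturbation of the generator does not change the essential growth bound \cite[Proposition IV.2.12]{EN}. \qed

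\begin{lem}\label{lem:dich}
Let $\beta>0$ be such that $e^\LL$ has no spectrum of modulus $e^\beta$ in $E^k_q$. There are $\xi_0,C>0$ such that, if $|\xi|\le\xi_0$ and $S\in C((-\infty,0];E^k_q)$ satisfies $|S(s)|_{k,q}\le e^{\beta s}$, then the equation $\partial_sh=\LL_\xi h+S$ has a solution in $C((-\infty,0];E^k_q)$ with $|h(s)|_{k,q}\le Ce^{\beta s}$.
\end{lem}

\pf{Lemma \ref{lem:dich}}
By (\ref{pert}), for small $\delta$ and $\xi_0$ the resolvent of $e^{\LL_\xi}$ is uniformly bounded on the annulus $e^{\beta-\delta}\le|\mu|\le e^{\beta+\delta}$. Let $P^-_\xi$ and $P^+_\xi$ be the spectral projections for the parts of the spectrum inside and outside the annulus. They commute with the semigroup, which extends to a group on the range of $P^+_\xi$. Cauchy's formula on the two boundary circles gives, uniformly in $\xi$,
\[
\|e^{s\LL_\xi}P^-_\xi\|\le Ce^{(\beta-\delta)s}\quad(s\ge0),\qquad\|e^{s\LL_\xi}P^+_\xi\|\le Ce^{(\beta+\delta)s}\quad(s\le0).
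\]
The required solution is
\[
h(s)=\int_{-\infty}^se^{(s-s')\LL_\xi}P^-_\xi S(s')\,ds'-\int_s^0e^{(s-s')\LL_\xi}P^+_\xi S(s')\,ds' .
\]
\qed

\section{Clustering of the homogeneous cooling state}\label{s:clus}

Here and in the next section we use Taylor's formula in the form
\begin{equation}\label{taylor}
V(t)=\sum_{i<m}t^iV_i+O(t^m)\quad\hbox{as operators from }X^{k+1}_{q+1}\hbox{ to }X^k_q .
\end{equation}
The operator $V_i$ is built from the Taylor coefficient $u_i$ of $u$ as $V$ is built from $u$. These coefficients satisfy $(i+1)u_{i+1}=-\sum_{l\le i}u_l\cdot\nabla u_{i-l}$. So they are trigonometric polynomials whenever $u_0$ is one.

\pf{Theorem \ref{th:anc}}
We have $\theta=t=e^s$. In Steps 1--3, $(k,q)$ stands for the larger pair $(k',q')$ of Proposition~\ref{prop:cont}. Fix $c,M$ such that every real continuous function with values in a small ball around $G$ in $X^{k+N}_{q+1}$ is $(c,M)$-admissible. Let $\Lambda$ be the corresponding exponent.

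By Proposition~\ref{prop:qc}, for all but countably many $\zeta\in(0,1)$, the numbers $\beta=n\zeta$, $n\ge1$, satisfy the hypothesis of Lemma~\ref{lem:dich} in all the spaces considered there. Increasing $\zeta$ only strengthens the theorem, so we assume that this holds. We then fix an integer $K>\Lambda/\zeta$.

\step{1. The approximate solution} Put $h_0=G$. For $1\le n\le K$ and $s\le0$ we solve
\[
(\partial_s+\eps\,w\cdot\nabla_x-\LL)h_n=\sum_{i=1}^{n-1}Q(h_i,h_{n-i})-\sum_{i=0}^{n-1}e^{(i+1)s}\,V_ih_{n-1-i}.
\]
Let $k_1=k+N+K$ and $q_1=q+1+K$. We claim that for small $\eps$ there are real solutions, which are trigonometric polynomials in $x$ of degree bounded independently of $\eps$, such that
\begin{equation}\label{hn}
\|h_n(s)\|_{k_1-n,\,q_1-n}\le C\,e^{n\zeta s}\quad\hbox{uniformly in }\eps .
\end{equation}
Assume this for the indices below $n$. The right-hand side is then a trigonometric polynomial in $x$. It is $O(e^{n\zeta s})$ in $X^{k_1-n}_{q_1-n}$, because $i+1+(n-1-i)\zeta\ge n\zeta$. On the Fourier mode $e^{2\pi i\,m\cdot x}$ the left-hand side is $\partial_s-\LL_{2\pi\eps m}$. Only finitely many modes occur, so Lemma~\ref{lem:dich} applies to all of them when $\eps$ is small. Summing the modes and taking the real part gives (\ref{hn}).

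Let $\bar g=\sum_{n=0}^Kh_n$. Its residual is
\[
\Rr=\sum_{n=0}^Kt\,\Big(V(t)-\sum_{i<K-n}t^iV_i\Big)h_n-\sum_{i,l\le K,\ i+l>K}Q(h_i,h_l),
\]
and therefore $\|\Rr\|_{k,q}\le Ce^{(K+1)\zeta s}$.

\step{2. The exact solution for small times} By (\ref{hn}), $\bar g$ is $(c,M)$-admissible on $(-\infty,s_1]$ if $s_1$ is sufficiently negative. Since $K\zeta>\Lambda$, the number $\eta$ of Proposition~\ref{prop:nl} is $O(e^{(K+1)\zeta s_1})$. We fix $s_1$, independently of $\eps$, so that $\eta\le\eta_0$. As $\Lambda\ge1$, we obtain a real solution $g$ of (\ref{R}) with
\[
\|g(s)-G\|_{k,q}\le Ce^{\zeta s},\qquad s\le s_1 .
\]

\step{3. Positivity} As $s\to-\infty$, $g$ converges uniformly to the positive continuous function $G$. So for each $R$ there is $s_R$ such that $g_-$ vanishes on $\{|w|\le R\}$ for $s\le s_R$. Then $\|g_-\|_{0,4}\ge R\,\|g_-\|_{0,3}$. Since $\|g\|_{N,4}$ is bounded, (\ref{neg}) shows that for $R$ large the function $\|g_-\|_{0,3}$ is non-increasing on $(-\infty,s_R]$. It tends to zero at $-\infty$, so it vanishes on this interval. By Gronwall's lemma it vanishes up to $s_1$.

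\step{4. Conclusion} Proposition~\ref{prop:cont} extends $g$ to $[s_1,\log T]$ for small $\eps$, with a uniform bound in the original space $X^k_q$. This proves the first estimate of the theorem. It follows that $j$ and $\nabla\cdot j$ are $O(t^\zeta)$ in $L^\infty$, and that $\rho^\eps\to1$ uniformly as $t\to0$. By (\ref{cont}), $\rho^\eps-\rho$ solves a continuity equation with velocity $u$, zero datum, and source $O(\eps t^{\zeta-1})$. Integration along trajectories gives $|\rho^\eps-\rho|\le C\eps$. The second identity in (\ref{cont}) gives the bound on $u^\eps-u$. \qed

\pf{Theorem \ref{th:main}(b)}

\step{1. Choice of the flow} We use the Knothe--Rosenblatt map. Let $\pi_i$ be the marginal of $\rho_*$ in $(x_1,\dots,x_i)$, with $\pi_0=1$, and set
\[
\Psi_i(x)=\frac1{\pi_{i-1}(x_1,\dots,x_{i-1})}\int_0^{x_i}\pi_i(x_1,\dots,x_{i-1},r)\,dr .
\]
Then $\Psi$ is a smooth diffeomorphism and $\Psi-\mathrm{id}$ is periodic. The matrix $\nabla\Psi$ is triangular with positive diagonal, and $\det\nabla\Psi=\rho_*$. For $u_0=\Psi^{-1}-\mathrm{id}$, the matrix $I+t\nabla u_0$ is triangular with positive diagonal when $0\le t\le1$. Thus, with $\rho_0=1$, we have $T_*>1$ and $\rho(1)=\rho_*$. We replace $u_0$ by a trigonometric polynomial so close to it in $C^1$ that $T_*>1$ and $|\rho(1)-\rho_*|\le\delta/2$. For small $\eps$, the solution given by Theorem~\ref{th:anc} with $T=1$ satisfies $|\rho^\eps(1)-\rho_*|\le\delta$.

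\step{2. Restarting at small times} Fix such an $\eps$. Let $t_n\to0$, $\mu_n=\eps/t_n$ and $T_n=\mu_n(1-t_n)$. By (\ref{scal}),
\[
f^n(t,x,v)=\mu_n^N\,f^\eps(t_n+t/\mu_n,x,\mu_nv)
\]
is a strong solution on $[0,T_n]$, and its density at time $T_n$ is $\rho^\eps(1)$. Its datum is $g^\eps(t_n,x,v-t_nu(t_n,x)/\eps)$, which tends to $G$ in $X^k_q$. The total mass does not depend on $n$, so it equals one. The total momentum $p_n$ tends to zero. The Galilean transform $f^n(t,x+(t-T_n)p_n,v+p_n)$ has zero momentum and keeps the other properties. \qed

\section{Convergence to the pressureless Euler system}\label{s:hydro}

We now take $t_0=\eps$ and use the time $\tau=s-\log\eps=\log(1+t/\eps)$. The datum for (\ref{R}) is $\gin(x,w)=\fin(x,u_0(x)+w)$. It belongs to $\Ss$ and has zero momentum at each $x$. Let $g_0$ solve
\begin{equation}\label{g0}
\partial_\tau g_0+\nabla_w\cdot(wg_0)=Q(g_0,g_0),\qquad g_0(0)=\gin .
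\end{equation}
For every $\alpha\in(0,1)$, Proposition~\ref{prop:cont} with $\eps=0$ and $u=0$, together with (\ref{uniq}), gives a solution $0\le g_0\in C([0,\infty);\Ss)$. At each $x$ it has mass $\rho_0(x)$ and zero momentum.

\subsection{Uniform estimates on the homogeneous flow}

We first remove the dependence of the threshold on the data in Theorem~\ref{th:MM}(ii).

\begin{lem}\label{lem:attr}
There is $\alpha_*=\alpha_*(N,b)\in[\alpha_1,1)$ such that, for $\alpha\in[\alpha_*,1)$, there is $\lambda>0$ with
\[
\sup_x|g_0(\tau,x,\cdot)-G_{\rho_0(x)}|_q\le C_q\,e^{-\lambda\tau}\qquad\hbox{for all }q\hbox{ and }\tau\ge0 .
\]
\end{lem}

\pf{Lemma \ref{lem:attr}}
Fix $x$. By the mass scaling we may assume $\rho_0(x)=1$. The function $F(t,v)=(1+t)^Ng_0(\log(1+t),x,(1+t)v)$ solves $\partial_tF=Q(F,F)$. Let $m_i=\int F|v|^i\,dv$. We have $\nu_F\ge|v|$, $m_1\le m_2^{1/2}$ and $m_2^{3/2}\le m_3$. So (\ref{Q5}) and (\ref{diss}) give
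\[
m_3'\le-(1-\gamma)\,m_4+C_0\,m_2^{1/2}m_3,\qquad 0\le-m_2'\le C_0\,(1-\alpha)\,m_3,
\]
where $C_0$ depends only on $N$ and $b$. Put $r=m_3/m_2^{3/2}$ and assume $3C_0(1-\alpha)\le1-\gamma$. Since $m_4\ge m_3^2/m_2$,
\[
r'\le m_2^{1/2}\,r\,\Big(C_0-\frac{1-\gamma}2\,r\Big).
\]
Let $r_*=4C_0/(1-\gamma)$. Whenever $r\ge r_*$ we have $r'\le-C_0m_2^{1/2}r$. In particular $r\le\max(r(0),r_*)$. Hence $(m_2^{-1/2})'\le C_0r$ is bounded, and $m_2^{1/2}\ge c/(1+t)$. This lower bound is not integrable, so $r(t_1)\le r_*$ at some time $t_1$. By compactness of the torus, $t_1$ can be chosen independent of $x$, and $m_2(t_1)$ stays in a compact subset of $(0,\infty)$.

We normalize the energy at time $t_1$ by (\ref{scal}) and apply Theorem~\ref{th:MM}(ii) with $M=r_*$. This requires only $\alpha\ge\alpha_2(r_*)$, a condition independent of the data. Since $G$ is a Schwartz function, the conclusion of that theorem, with $\lambda\le1$, is preserved by bounded time shifts and by the scalings used here. We obtain the lemma for $q=2$.

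In particular $|g_0|_2$ is bounded. For $q\ge3$, (\ref{Q4}) then gives $\frac d{d\tau}|g_0|_q\le-(1-\gamma)|g_0|_{q+1}+C|g_0|_q$. As the mass is constant, all moments are bounded uniformly in $\tau$ and $x$. We conclude with the inequality $|h|_q^2\le|h|_0\,|h|_{2q}$. \qed

From now on, except in Subsection~\ref{ss:cond}, we assume $\alpha\in[\alpha_*,1)$. Let $U_x(\tau,\tau')$ be the solution operator of
\[
\partial_\tau h+\nabla_w\cdot(wh)=2Q(g_0(\tau,x,\cdot),h).
\]

\begin{lem}\label{lem:U}
For $q\ge3$ there are $C,\lambda>0$ such that, for all $x$ and $\tau\ge\tau'\ge0$,
\[
|U_x(\tau,\tau')h|_q\le C\,e^{\beta(\tau-\tau')}\,|h|_q .
\]
Here $\beta=1$ in general, $\beta=0$ if $h$ has zero momentum, and $\beta=-\lambda$ if $h$ has zero mass and momentum. The same bounds hold for $e^{(\tau-\tau')\LL}$.
\end{lem}

\pf{Lemma \ref{lem:U}}
Again we may assume unit mass. Both flows conserve the mass and multiply the momentum by $e^{\tau-\tau'}$. So the two subspaces in the statement are invariant.

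\step{1. The semigroup} Consider $\LL$ on the subspace of $E^0_q$ with zero mass and momentum. By Proposition~\ref{prop:qc}, if the semigroup did not decay exponentially there, the resolvent would have a pole $\mu$ of finite multiplicity with $\mathrm{Re}\,\mu\ge0$. The range of $\mu-\LL$ would then be a proper closed subspace. But by Theorem~\ref{th:MM}(i), the equation $(\mu-\LL)h=S$ has a solution $h\in E^0_{q+1}$ in the subspace for a dense set of $S$. Such an $h$ is in the domain of the generator, by uniqueness in Proposition~\ref{prop:lin}. This is a contradiction.

Differentiating the profile equation gives
\[
\LL\,\partial_{w_i}G=\partial_{w_i}G,\qquad\LL\,(\partial_\rho G_\rho|_{\rho=1})=0 .
\]
The functions $\partial_{w_i}G$ have zero mass and independent momenta. The last function has unit mass and zero momentum. The three bounds for $e^{\tau\LL}$ follow.

\step{2. Perturbation} By Duhamel's formula, (\ref{Q1}), Remark~\ref{rem:hom} and Lemma~\ref{lem:attr}, there is $\lambda'>0$ such that
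\[
\|U_x(\tau+1,\tau)-e^\LL\|_{E^0_q\to E^0_q}\le Ce^{-\lambda'\tau}.
\]
On each of the three spaces use the equivalent norm $\sup_{s\ge0}e^{-\beta s}|e^{s\LL}h|_q$. In this norm $U_x(\tau+1,\tau)$ is bounded by $e^\beta(1+Ce^{-\lambda'\tau})$. The product $\prod_{n\ge0}(1+Ce^{-\lambda'n})$ converges. Intervals of length less than one are handled by Remark~\ref{rem:hom}. \qed

\subsection{The expansion}

We insert $g=\sum\eps^ng_n$ into (\ref{R}), using (\ref{taylor}), $\theta=\eps e^\tau$ and $t=\eps(e^\tau-1)$. For $n\ge1$ this leads to $g_n(0)=0$ and
\begin{equation}\label{gn}
\begin{split}
&\partial_\tau g_n+\nabla_w\cdot(wg_n)-2Q(g_0,g_n)\\
&\qquad=\sum_{i=1}^{n-1}Q(g_i,g_{n-i})-w\cdot\nabla_xg_{n-1}-e^\tau\sum_{i=0}^{n-1}(e^\tau-1)^i\,V_ig_{n-1-i}.
\end{split}
\end{equation}
Proposition~\ref{prop:lin} provides solutions $g_n\in C([0,\infty);\Ss)$. They do not depend on $\eps$.

\begin{prop}\label{prop:gn}
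For all $n\ge0$, $a$ and $q$, we have $\sup_x|\partial^ag_n(\tau,x,\cdot)|_q\le C_{n,a,q}\,e^{n\tau}$.
\end{prop}

\pf{Proposition \ref{prop:gn}}
We argue by induction on $n$, then on $|a|$, for all $q$ at once. The case $n=0$, $a=0$ is Lemma~\ref{lem:attr}. Otherwise $h=\partial^ag_n$ solves
\[
\partial_\tau h+\nabla_w\cdot(wh)+|a_w|\,h-2Q(g_0,h)=S,
\]
where $S$ involves only quantities already estimated, and $|S|_q\le Ce^{n\tau}$. Thus
\[
h(\tau)=e^{-|a_w|\tau}U_x(\tau,0)h(0)+\int_0^\tau e^{-|a_w|(\tau-\tau')}U_x(\tau,\tau')S(\tau')\,d\tau' .
\]
We apply Lemma~\ref{lem:U} in three cases.

If $n=0$, then $S$ is a sum of collision terms. It has zero mass and momentum, so the integral is bounded. The first term is bounded too: either $|a_w|\ge1$, or $h(0)=\partial_x^{a_x}\gin$ has zero momentum.

If $n\ge1$ and $n+|a_w|\ge2$, then $h(0)=0$, and the bound with $\beta=1$ gives $|h|_q\le Ce^{n\tau}$.

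There remains the case $n=1$, $a_w=0$, where that bound would lose a factor $\tau$. The part $-w\cdot\nabla_x\partial^ag_0$ of $S$ is bounded, so it contributes $O(e^\tau)$. The rest of $S$ consists of collision terms and of $-e^\tau\partial^a(V_0g_0)$. For any $g$ with momentum $j$,
\[
\int w\,V_0g\,dw=u_0\cdot\nabla_xj+(\nabla u_0)\,j+(\nabla\cdot u_0)\,j,
\]
and this vanishes for $g=g_0$. So the rest of $S$ has zero momentum. The bound with $\beta=0$ shows that it also contributes $O(e^\tau)$. \qed

\pf{Theorem \ref{th:hydro}(i)--(iii)}

\step{1. Small macroscopic times} In this step $(k,q)$ stands for the pair $(k',q')$ of Proposition~\ref{prop:cont}. We have $\kappa(g_0)=(1-\gamma)\rho_0$. By Proposition~\ref{prop:gn}, $g_0$ is $(2c,M/2)$-admissible on $[0,\infty)$ for some $c,M$. Let $\Lambda$ correspond to $(c,M)$, fix an integer $K>\Lambda$, and put $\bar g=\sum_{n=0}^K\eps^ng_n$. Its residual is
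\[
\eps^{K+1}w\cdot\nabla_xg_K+\sum_{n=0}^K\theta\Big(V(t)-\sum_{i<K-n}t^iV_i\Big)\eps^ng_n-\sum_{i,l\le K,\ i+l>K}\eps^{i+l}Q(g_i,g_l).
\]
By Proposition~\ref{prop:gn}, $\eps^ng_n=O(\theta^n)$ in $\Ss$, uniformly in $\eps$. Since $\eps\le\theta$ and $t\le\theta$, the residual is $O(\theta^{K+1})$ in $X^k_q$.

If $\theta_1\le T$ is small, independently of $\eps$, then $\bar g$ is $(c,M)$-admissible for $\eps\le\theta\le\theta_1$, and
\[
\eta\le C\int_0^{\theta_1}\Big(\frac{\theta_1}\theta\Big)^\Lambda\theta^{K+1}\,\frac{d\theta}\theta\le C\,\theta_1^{K+1}\le\eta_0 .
\]
For $\eps<\theta_1$, Proposition~\ref{prop:nl} gives a non-negative solution $g^\eps$ with datum $\gin$ on this interval. Since $\Lambda\ge1$, it satisfies
\begin{equation}\label{key}
\|g^\eps-g_0(\tau)\|_{k,q}\le C\,\theta .
\end{equation}

\step{2. Up to time $T$} The interval $\theta_1\le\theta\le T+\eps$ has bounded length in the variable $s$. For small $\eps$, Proposition~\ref{prop:cont} extends $g^\eps$ to it, with a uniform bound in the original space $X^k_q$. Together with (\ref{uniq}) this proves (i), and (\ref{key}) holds on all of $[0,T]$ with a larger constant. Interpolation between Lemma~\ref{lem:attr} and Proposition~\ref{prop:gn} gives $\|g_0(\tau)-G_{\rho_0}\|_{k,q}\le Ce^{-\lambda\tau}$ for some $\lambda>0$. This proves (iii).

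\step{3. The hydrodynamic fields} Since $g_0$ has zero momentum, (\ref{key}) shows that $j$ and $\nabla\cdot j$ are $O(\theta)$ in $L^\infty$. Both right-hand sides in (\ref{cont}) are therefore $O(\eps)$. This gives the first estimate in (ii). Finally $(1+t/\eps)^2\Theta^\eps$ is the temperature of $g^\eps(t,x,\cdot)$. It is bounded above by (i). It is bounded below because $g^\eps$ is non-negative, bounded in $L^\infty$, and has mass bounded below. \qed

\subsection{The local velocity distribution}

\begin{lem}\label{lem:H}
If $I+tB$ is invertible for $0\le t\le T$, problem (\ref{H}) has at most one solution in $C((0,T];\Ss(\R^N))$.
\end{lem}

\pf{Lemma \ref{lem:H}}
We may assume $\rho_0=1$. Two solutions $\Gamma,\tilde\Gamma$ both have mass $1/\det(I+tB)$. So $h=\Gamma-\tilde\Gamma$ has zero mass and momentum. With $s=\log t$,
\[
\partial_sh=\LL h+S,\qquad S=Q(\Gamma+\tilde\Gamma-2G,h)+t\,(Aw)\cdot\nabla_wh,
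\]
and $S$ also has zero mass and momentum. By Lemma~\ref{lem:U},
\[
h(s)=\int_{-\infty}^se^{(s-s')\LL}S(s')\,ds' .
\]
Suppose that $|h|_3=O(t^p)$, which is true for $p=1$. Interpolation gives $|h|_{1,4}=O(t^{p-1/2})$. Then $|S|_3=O(t^{p+1/2})$, and hence $|h|_3=O(t^{p+1/2})$. So $|h|_3=O(t^p)$ for every $p$. On the other hand, as in (\ref{uniq}), we have $|h(t)|_3\le(t/t')^C|h(t')|_3$ for $t'<t$. Letting $t'\to0$ gives $h=0$. \qed

\pf{Theorem \ref{th:hydro}(iv)}
For every $(k,q)$, the family $g^\eps$ is bounded in $X^k_q$ once $\eps$ is small. By (\ref{R}), so is $\partial_tg^\eps$ away from $t=0$. By the theorems of Rellich and Ascoli, any sequence $\eps\to0$ has a subsequence along which $g^\eps\to g$ in every $X^k_q$, locally uniformly on $(0,T]$. The limit solves (\ref{R}) with $\eps=t_0=0$. By (iii), $g=G_{\rho_0}+O(t)$ in $\Ss$.

Along a trajectory, $g$ therefore solves the first line of (\ref{H}). Taking moments shows that its mean velocity $\bar w(t)=O(t)$ obeys $t\bar w'=\bar w-tA\bar w$. This is exactly the condition for $\Gamma(t,w)=g(t,w+\bar w(t))$ to solve the same equation. So $\Gamma$ solves (\ref{H}), and by Lemma~\ref{lem:H} it does not depend on the subsequence. The left-hand side in (iv) is $g^\eps$ recentred at its mean velocity. Hence the whole family converges to $\Gamma$.

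If $\Gamma$ solves (\ref{H}) for $B$, then $\Gamma(\mu\,\cdot)$ solves it for $\mu B$. By uniqueness, $\Gamma(t)$ depends only on $\rho_0$ and $tB$, and it depends on $\rho_0$ through the mass scaling. Since $I-tA=(I+tB)^{-1}$ and $\rho=\rho_0\det(I-tA)$, the limit has the stated form. For $B=0$ the solution is $G_{\rho_0}$.

Finally, suppose that $\Gamma$ is radial on a time interval. By (\ref{H}), the function $(Aw)\cdot\nabla_w\Gamma=(w\cdot Aw)\,|w|^{-1}\partial_{|w|}\Gamma$ is radial there. As $\Gamma$ is not constant, $w\cdot Aw$ is constant on some sphere. So the symmetric part of $A$ is a multiple of the identity. \qed

\subsection{Arbitrary restitution coefficients}\label{ss:cond}

We end with a modulated energy argument, of the kind used in \cite{KV} for another monokinetic limit.

\begin{prop}\label{prop:cond}
Let $\alpha\in(0,1)$, and let $\fin$ and $T$ be as in Theorem~\ref{th:hydro}. Assume that strong solutions $f^\eps$ with datum $\fin$ exist on $[0,T]$ for a sequence $\eps\to0$. Then $f^\eps(t)\rightharpoonup\rho(t)\,\delta_{v=u(t)}$ for each $t\in(0,T]$.
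\end{prop}

\pf{Proposition \ref{prop:cond}}
By (\ref{diss}) and (\ref{E}), the function $W^\eps=\iint f^\eps|v-u|^2\,dx\,dv$ satisfies $(W^\eps)'\le2\|\nabla u\|_\infty W^\eps$. Fix $\ell>0$. For $0\le\tau\le\ell$ the residual of $g_0$ in (\ref{R}) is $O(\eps)$. By Proposition~\ref{prop:nl} and uniqueness,
\[
W^\eps\big(\eps(e^\ell-1)\big)\longrightarrow e^{-2\ell}\iint g_0(\ell)\,|w|^2\,dx\,dw .
\]
The last integral is bounded in $\ell$. Indeed, by (\ref{g0}), (\ref{diss}) and Jensen's inequality, the energy $m_2$ of $g_0$ at each $x$ satisfies $m_2'\le2m_2-c\,m_2^{3/2}$. Letting $\ell\to\infty$ shows that $W^\eps(t)\to0$ for $t>0$, boundedly on $[0,T]$. By (\ref{cont}), $\rho^\eps$ solves the continuity equation with velocity $u$ up to the divergence of a flux whose $L^1$ norm is $O(\sqrt{W^\eps})$. Testing against smooth functions transported by $u$ gives $\rho^\eps(t)\rightharpoonup\rho(t)$, and the claim follows. \qed

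\appendix

\section{Appendix: Estimates on the collision operator}

Translation invariance gives the Leibniz rule $\partial Q(g,h)=Q(\partial g,h)+Q(g,\partial h)$, and the same holds for $Q^+$ and $Q_n$. The following estimates of Povzner type are classical in nature (see \cite{MM2,GMM}). We prove them in the form needed above.

\begin{lem}\label{lem:Q}
There is $\gamma\in(0,1)$, depending only on $N$ and $b$, such that the following holds for $q\ge3$ and $\omega=\la v\ra^q$, with constants independent of $\alpha$.
\begin{itemize}
\item[(i)] We have, with $k\ge2N$ in the second line,
\begin{align}
|Q(g,h)|_q&\le C\,(|g|_{q+1}|h|_q+|g|_q|h|_{q+1}),\label{Q1}\\
\|Q(g,h)\|_{k,q}&\le C\,(\|g\|_{k,q+1}\|h\|_{k,q}+\|g\|_{k,q}\|h\|_{k,q+1}).\label{Q2}
\end{align}
\item[(ii)] For real $g$ and complex $h$,
\begin{align}
\int2Q^+(|g|,|h|)\,\omega&\le\gamma\,|g|_0|h|_{q+1}+C|g|_{q+1}|h|_q,\label{Qgain}\\
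\int\big(2Q^+(|g|,|h|)+\nu_{|h|}|g|-\nu_g|h|\big)\,\omega&\le-\kappa(g)|h|_{q+1}+C|g|_{q+1}|h|_q .\label{Q3}
\end{align}
The left-hand side of (\ref{Q3}) bounds $\mathrm{Re}\int2Q(g,h)\,\overline{\operatorname{sign}h}\;\omega$.
\item[(iii)] For $g\ge0$, with $m_i=\int g|v|^i$,
\begin{align}
\int Q(g,g)\,\omega&\le-(1-\gamma)\int\nu_g\,g\,\omega+C|g|_2|g|_q,\label{Q4}\\
\int Q(g,g)\,|v|^3&\le-(1-\gamma)\int\nu_g\,g\,|v|^3+C(m_1m_3+m_2^2).\label{Q5}
\end{align}
\item[(iv)] For the truncated operators $Q_n$, point (i) holds uniformly in $n$. So do (\ref{Q3}) and (\ref{Q4}) for $g\ge0$, without the first term on their right-hand sides.
\end{itemize}
\end{lem}

\pf{Lemma \ref{lem:Q}}
We have $|v'-v_*|=p_+|z|$ and $|v'_*-v_*|=p_-|z|$, where
\[
p_+=\tfrac14\,|(3-\alpha)\hat z+(1+\alpha)\sigma|,\qquad p_-=\tfrac14\,(1+\alpha)\,|\hat z-\sigma| .
\]
These depend only on $\alpha$ and $\hat z\cdot\sigma$. They satisfy $p_+^2+p_-^2\le1$, and both are positive for almost every $\sigma$. By continuity in $\alpha$,
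\[
\gamma:=\max_{0\le\alpha\le1}\int b\,(p_+^3+p_-^3)\,d\sigma<1 .
\]
From $\la v'\ra\le p_+\la v\ra+2\la v_*\ra$ and $\la v'_*\ra\le p_-\la v\ra+2\la v_*\ra$ we get
\begin{equation}\label{pov}
\int b\,(\omega'+\omega'_*)\,d\sigma\le\gamma\,\omega+C\,\big(\la v\ra^{q-1}\la v_*\ra+\omega_*\big).
\end{equation}
Together with $|z|\le\la v\ra+\la v_*\ra$, this gives (\ref{Q1}) and (\ref{Qgain}). For (\ref{Q2}), apply the Leibniz rule and take the supremum in $x$ of the factor with at most $k/2$ derivatives. For (\ref{Q3}), note that $\big||z|-\la v\ra\big|\le2\la v_*\ra$, so that $\nu_g(v)\ge\la v\ra\int g-2|g|_1$.

The left-hand side of (\ref{pov}) is symmetric in $v$ and $v_*$. Applying (\ref{pov}) with the larger of the two velocities in the role of $v$, we find
\[
\int b\,(\omega'+\omega'_*-\omega-\omega_*)\,d\sigma\le-(1-\gamma)(\omega+\omega_*)+C\,\big(\la v\ra^{q-1}\la v_*\ra+\la v\ra\la v_*\ra^{q-1}\big).
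\]
This gives (\ref{Q4}). The same argument with $|\cdot|$ in place of $\la\cdot\ra$ gives (\ref{Q5}). For (iv), discard the non-positive terms $(\gamma-1)\omega$ and $-(1-\gamma)(\omega+\omega_*)$ in these pointwise bounds, and then use $\min(|z|,n)\le|z|$. \qed

\begin{lem}\label{lem:comp}
For a Schwartz function $\varphi$, $q\ge3$ and $R>0$, the operator $\KK_\varphi h=2Q^+(\varphi,h)-\nu_h\varphi$ is compact from $L^1(\{|v|\le R\})$ to $E^0_q$.
\end{lem}

\pf{Lemma \ref{lem:comp}}
The map $\phi\mapsto Q^+(\phi,\delta_0)$ is positive, and bounded from $E^0_{q+1}$ to the measures with $q$ finite moments. If $\phi$ is radial, its image is a mixture of dilates of $|v|\phi$ by the factors $p_\pm>0$, so it is absolutely continuous. Every bounded compactly supported $\phi$ is dominated by a radial one. By density, the map therefore takes its values in $E^0_q$.

The function $Q^+(\varphi,\delta_v)$ is the translate by $v$ of $Q^+(\varphi(\cdot+v),\delta_0)$. Hence $v\mapsto\KK_\varphi\delta_v$ is continuous with values in $E^0_q$. Since $\KK_\varphi h=\int h(v)\,\KK_\varphi\delta_v\,dv$, the image of the unit ball lies in the closed absolutely convex hull of a compact set. This hull is compact. \qed

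\end{document}
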